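\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\C{\mathbb C}
\def\T{\mathbb T}
\def\id{\mathrm{id}}
\def\dist{\operatorname{dist}}

\begin{document}

\title{\bf Non-elliptic closed characteristics on convex hypersurfaces with finitely many closed orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Long and Zhu conjectured in 2002 that if a compact strictly convex $C^2$ hypersurface in $\R^{2n}$ carries only finitely many closed characteristics, then all of them are elliptic. We disprove this conjecture. For every finite $m$, all large $n$ and every $l\ge1$, we construct $C^m$ hypersurfaces, arbitrarily close to a round sphere, with exactly $n+l$ closed characteristics. Of these, $l$ have $2n-4$ Floquet multipliers off the unit circle. The construction also gives Finsler spheres with finitely many closed geodesics, some of which are exponentially unstable.
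\end{abstract}

\bigskip
\noindent{\bf AMS Subject Classification:} 37J25, 37J46, 53C22

\bigskip
\noindent{\bf Key Words.} closed characteristics, linear stability, Long--Zhu conjecture, convex Hamiltonian systems, closed geodesics

\section{Introduction}

This paper concerns the linear stability of the solutions of the fixed energy problem
\begin{equation}\label{1.1}
\dot z=JH'(z),\qquad H(z)=1,\qquad z(\tau)=z(0),
\end{equation}
where $J$ is the standard symplectic matrix and $H$ is positively homogeneous of degree two on $\R^{2n}$. Away from the origin we assume that $H$ is of class $C^m$, $m\ge2$, and that $H''>0$. We then call $\Sigma=H^{-1}(1)$ a strictly convex $C^m$ hypersurface.

A solution with minimal period $\tau$ is a closed characteristic, and two solutions with the same image are counted as one. Its Floquet multipliers are the eigenvalues of $\gamma(\tau)$, where $\dot\gamma=JH''(z(t))\gamma$ and $\gamma(0)=I_{2n}$. The multiplier $1$ occurs at least twice. The orbit is \emph{nondegenerate} if it occurs exactly twice, \emph{elliptic} if all $2n$ multipliers lie on the unit circle, and \emph{hyperbolic} if only two do.

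For a single known orbit, stability can be tested through the eigenvalue problem of the linearized system. The Hill-type and Krein-type trace formulas of Hu, Ou and Wang \cite{HOW} and of Hu and Wang \cite{HW} are tools for this purpose. The global problem is to decide which orbits are forced to be stable by convexity; see \cite{Ek}. The model is an irrational ellipsoid, which has $n$ closed characteristics, all elliptic. Long and Zhu \cite[\S1.1]{LZ} proposed that finiteness alone forces this stability.

\medskip
\noindent{\bf Conjecture (Long--Zhu).} \emph{If a strictly convex $C^2$ hypersurface in $\R^{2n}$ has finitely many closed characteristics, then each of them is elliptic.}
\medskip

They proved that at least one is elliptic, and Hu and Ou \cite{HO} proved that at least two are. The conjecture holds for $n=2$ by \cite{HWZ,Lo}; see also \cite{WHL}. For $n=3$ it has recently been confirmed for smooth nondegenerate hypersurfaces; see Liu and Ou \cite{LO} and \c{C}ineli, Ginzburg and G\"urel \cite{CGG2}. In every dimension, a smooth convex hypersurface with a hyperbolic closed characteristic has infinitely many closed characteristics \cite{CGGM}. Our main result is that the conjecture is nevertheless false.

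\begin{thm}\label{thm1}
For every integer $m\ge2$ there is $n_0(m)$ with the following property. For all $n\ge n_0(m)$ and $l\ge1$ there are strictly convex $C^m$ hypersurfaces in $\R^{2n}$, arbitrarily $C^m$-close to a round sphere and invariant under $z\mapsto e^{tJ}z$, which have exactly $n+l$ closed characteristics. Among these, $n$ are nondegenerate and elliptic. Each of the other $l$ has the Floquet multipliers
\[
\underbrace{\mu,\dots,\mu}_{n-2},\quad \underbrace{\mu^{-1},\dots,\mu^{-1}}_{n-2},\quad 1,\ 1,\ 1,\ 1
\]
for some real $\mu>1$.
\end{thm}

\begin{rem}
Thus the conjecture cannot be repaired by assuming central symmetry, pinching, or any fixed finite number of derivatives. The elliptic orbits can form an arbitrarily small fraction of all orbits. The unstable orbits fail to be hyperbolic by only one pair of multipliers, which should be compared with \cite{CGGM}.

The unstable orbits are degenerate. This is consistent with \cite{CGG1}, where a smooth, nondegenerate, centrally symmetric convex hypersurface is shown to have either $n$ or infinitely many closed characteristics. We do not decide the conjecture for nondegenerate hypersurfaces, for $C^\infty$ hypersurfaces, or in low dimensions, and we do not try to optimize $n_0(m)$.
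\end{rem}

The same question arises for closed geodesics, where the linearized equation is a Sturm--Liouville system. Here the model is given by Katok's Finsler metrics on $S^n$ \cite{Ka1,Zi}. They have $2[\frac{n+1}2]$ prime closed geodesics, all elliptic.

\begin{thm}\label{thm2}
For every $m\ge2$, all sufficiently large $n$ and every $l\ge1$, there are Finsler metrics of class $C^m$ on $S^n$, arbitrarily $C^m$-close to the round metric, with exactly $2[\frac{n+1}2]+l$ prime closed geodesics. For $l$ of them, the linearized Poincar\'e map has $2n-4$ eigenvalues off the unit circle.
\end{thm}

Both theorems follow from a result on torus actions. It says that an unstable rest point can be inserted into a linear flow without creating any periodic orbit.

\begin{thm}\label{thm3}
For every $m\ge2$ there is $d_0(m)$ with the following property. Let $M$ be a connected symplectic manifold of dimension $2k+2$ with an effective Hamiltonian action of $\T^{d+1}$, where $d\ge d_0(m)$, and with moment map $\mathcal I$. For almost every $a\in\R^{d+1}$ and every nonempty $\T^{d+1}$-invariant open set $O\subset M$, there are a compact $\T^{d+1}$-invariant set $K\subset O$ and a function $F\in C^m(M)$ such that:

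\noindent i) $F=\langle a,\mathcal I\rangle$ outside $K$;

\noindent ii) in $K$, the Hamiltonian flow of $F$ has exactly one rest point and no nonconstant periodic orbit;

\noindent iii) the linearization at this rest point has the eigenvalue $0$ with multiplicity two, and real eigenvalues $\pm\nu\ne0$ with multiplicity $k$ each.
\end{thm}

To prove Theorem \ref{thm3} we first insert a plug containing the rest point. Plugs go back to Wilson \cite{Wi}; for Hamiltonian and Reeb versions see \cite{Gi,GRZ}. Ours is not a plug in the strict sense, since it scatters the orbits that cross it, and the scattering map is singular. We cancel the singularity one scale at a time. At scale $\delta$ the map to be cancelled has derivatives of size $\delta^{-A}$, where $A$ \emph{does not depend on the dimension}. Its support is so thin that it does not return to itself for about $\delta^{-d/6}$ iterates. If $d$ is large, the cancellation can be spread over these iterates at a cost which is summable in $C^m$.

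Three of the devices used here are classical. Passing to a limit of conjugates of a rotation is due to Anosov and Katok \cite{AK}, although our rotation is fixed and Diophantine. Spreading a perturbation along a long orbit segment goes back to Pugh \cite{Pu}, and slowing down a saddle to Katok \cite{Ka2}.

Section 2 constructs the plug and estimates its scattering map. Section 3 removes the periodic orbits and proves Theorem \ref{thm3}. Section 4 derives the examples of Theorems \ref{thm1} and \ref{thm2}.

\section{Scattering estimates for a Hamiltonian plug}

The aim of this section is to approximate a singular scattering map by smooth ones with polynomial bounds. Let $k\ge2$. We use coordinates $(x,y,w)\in\R^2\times\R^{2k}$, with $w=(q,p)$, and Hamilton's equations
\[
\dot x=f_y,\qquad \dot y=-f_x,\qquad \dot q=f_p,\qquad \dot p=-f_q .
\]
Norms are Euclidean norms and the associated operator norms. The letter $A$ denotes constants that depend at most on $m$, and in particular \emph{not on $k$}. The letters $C,c$ denote positive constants that may depend on $k$, but not on the parameter $\delta$ below.

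Fix three smooth functions on $[0,\infty)$:
\begin{itemize}
\item $\Theta$ is nondecreasing, with $\Theta(t)=t$ for $t\le\frac12$ and $\Theta(t)=1$ for $t\ge1$;
\item $\chi$ takes values in $[0,1]$, with $\chi(t)=1$ for $t\le\frac12$ and $\chi(t)=0$ for $t\ge1$;
\item $b$ is nondecreasing and unbounded, and vanishes exactly on $[0,1]$.
\end{itemize}
Put
\[
r=|q|^2+|p|^2,\qquad u=|q|^2-|p|^2,\qquad v=p\cdot q,\qquad \xi=x^2+y^2+b(r),
\]
and define the plug by
\begin{equation}\label{2.1}
f=y\,\Theta(\xi)+\lambda\,\chi(\xi)\,v .
\end{equation}
Then $f=y$ outside the compact set $\{\xi\le1\}$. We fix $\lambda\in(0,1)$, independent of $k$, so small that
\begin{equation}\label{2.2}
f_y=\Theta(\xi)+2y^2\Theta'(\xi)+2\lambda y\chi'(\xi)v\ \ge\ \tfrac12\Theta(\xi).
\end{equation}
In the \emph{core} $\{x^2+y^2\le\frac12,\ r\le1\}$ we have
\begin{equation}\label{2.3}
f=y(x^2+y^2)+\lambda\,p\cdot q .
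\end{equation}
Thus $\dot x\ge0$, with equality only on $\{x=y=0,\ r\le1\}$, where $\dot q=\lambda q$ and $\dot p=-\lambda p$. It follows that \emph{the origin is the only complete orbit on which $x$ is constant}. The linearization at the origin has the eigenvalues $0,0$ and $\pm\lambda$, the latter $k$ times each.

Consider any smooth function equal to $y$ outside $\{\xi\le1\}$. If its orbit through $(-2,E,w)$ reaches $\{x=2\}$, it does so at a point $(2,E,w')$. We call $(E,w)\mapsto(E,w')$ the \emph{scattering map}. It is the identity outside a fixed ball $V_*=\{|(E,w)|\le B\}$ containing the projection of $\{\xi\le1\}$. If all orbits cross the strip $|x|\le2$ from left to right, the scattering map is a diffeomorphism which is symplectic on each slice $E=\mathrm{const}$, and it depends smoothly on parameters.

Let $S$ be the scattering map of $f$. It is only partially defined, because some orbits converge to the origin. For $0<\delta\le\rho$ put
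\[
N_\delta=\{x^2+y^2\le\rho^2,\ r\le2\delta^2\}.
\]
The first lemma shows that the incoming orbits which meet $N_\delta$ form a set that is thin in every $q$-direction.

\begin{lem}\label{thin}
If $\rho$ is small enough, there are compact sets $V(\delta)\subset V_*$, $0<\delta\le\rho$, increasing with $\delta$, such that:

\noindent i) if $(E,w)\notin V(\delta)$, the orbit of $f$ through $(-2,E,w)$ does not meet $N_\delta$;

\noindent ii) if $(E,Q,P)$ and $(E,Q',P)$ belong to $V(\delta)$, then $|Q-Q'|\le C\delta^{1/3}$.
\end{lem}

\begin{proof}
Let $\rho\le\frac1{12}$. On the hypersurface $\Pi=\{x-|p|^2=-\frac14\}$ we use the coordinates $(p,y,q)$. Consider the following subsets of $\Pi$, which lie in the core:
\[
\Pi_\delta=\{|p|^2\le\tfrac13,\ |y|\le\rho,\ |q|\le2\delta\},\qquad
Z=\{|p|^2\le\tfrac13,\ y=0,\ q=0\}.
\]
On $N_\delta$ we have $x-|p|^2>-\frac14$. Follow a point of $N_\delta$ backwards. While it stays in the core, $x$ and $|q|$ do not increase and $y(x^2+y^2)$ is conserved. Hence $x\le\rho$, $|q|\le2\delta$ and $|y|\le\rho$. As long as $x-|p|^2\ge-\frac14$, we also have $x\ge-\frac14$ and $|p|^2\le\frac13$. So the point cannot leave the core before it meets $\Pi_\delta$. Therefore every orbit that comes from $\{x=-2\}$ and meets $N_\delta$ passes through $\Pi_\delta$.

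The subspace $\{y=0,\ q=0\}$ is invariant, and on it
\[
\dot x=\Theta(\xi),\qquad \dot p=-\lambda\chi(\xi)p .
\]
There the derivative of $x-|p|^2$ is positive except at the origin. Hence $Z$ is transverse to the flow in this subspace, and each orbit meets $Z$ at most once. The backward orbit of a point of $Z$ reaches $\{x=-2\}$. Otherwise it would stay in a compact set not containing the origin, on which this derivative has a positive lower bound.

Following the flow backwards to $\{x=-2\}$ therefore defines a smooth map
\[
(p,y,q)\longmapsto(E,Q,P)
\]
on a neighbourhood of $Z$ in $\Pi$, and this map does not depend on $\rho$. For small $\rho$ the neighbourhood contains $\Pi_\delta$. We let $V(\delta)$ be the image of $\Pi_\delta$. This gives i).

By the properties of $Z$ just shown, $P_0(p)=P(p,0,0)$ is an injective immersion of a closed ball. So $|P_0(p)-P_0(p')|\ge c|p-p'|$. The involution $(y,q)\mapsto(-y,-q)$ changes the signs of both $f$ and the symplectic form, so it commutes with the flow. Hence $P$ is even in $(y,q)$, and the differential of $P-P_0$ vanishes on $Z$. The Lipschitz constant of $P-P_0$ on $\Pi_\delta$ is thus $O(\rho)$.

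Take two points of $\Pi_\delta$ whose images have the same $E$ and $P$. If $\rho$ is small, the last two estimates give
\begin{equation}\label{2.4}
|p-p'|\le\tfrac14|y-y'|+\delta,\qquad\text{and hence}\qquad |x-x'|\le\tfrac12|y-y'|+2\delta .
\end{equation}
By (\ref{2.3}), the values of $y(x^2+y^2)$ at the two points differ by at most $4\delta$. The solution $y(x,e)$ of $y(x^2+y^2)=e$ is $1$-Lipschitz in $x$, since $|2xy|\le x^2+3y^2$. It also satisfies $|y(x,e)-y(x,e')|^3\le4|e-e'|$. Thus $|y-y'|\le|x-x'|+C\delta^{1/3}$. Together with (\ref{2.4}), this shows that the two points are at distance at most $C\delta^{1/3}$. The same then holds for their images, which proves ii).
\end{proof}

Next we modify $f$ in $N_\delta$ so that all orbits cross the plug. Removing the rest point is not enough, since a long passage near a saddle produces exponentially large derivatives. We also slow the saddle down.

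Fix $\xi_0\in(0,\frac12)$, independent of $k$, such that
\begin{equation}\label{2.5}
4\sqrt{\xi_0}\,\Big(\max_{\{b\le1\}}b'+\max|\chi'|\Big)\le\lambda .
\end{equation}
Fix $\rho$ as in Lemma \ref{thin} with $\rho^2<\xi_0/2$. Put $\kappa=\chi((x^2+y^2)/\rho^2)$, $\sigma=\Theta(r/\delta^2)$ and
\[
f_\delta=f+\kappa\,\Big[\delta^3y\,\chi\Big(\frac r{2\delta^2}\Big)-\lambda(1-\sigma)v\Big].
\]
Then $f_\delta=f$ outside $N_\delta$.

\begin{lem}\label{time}
There is $\delta_*\in(0,\rho]$ such that the following holds for $\delta\le\delta_*$. Along every orbit of $f_\delta$ we have $\dot x\ge0$. Every orbit segment in the strip $|x|\le2$ has duration at most $C\delta^{-3}$, and along it
\begin{equation}\label{2.6}
\int\|f_\delta''\|\,dt\le A\log\frac1\delta+C .
\end{equation}
\end{lem}

\begin{proof}
In $N_\delta$ we have $f_y\ge\xi$. The term of $\partial_yf_\delta$ containing $\kappa_y$ is $O(\delta^2)$, and it vanishes unless $\xi\ge\rho^2/2$. Together with (\ref{2.2}), this shows that for small $\delta$
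\begin{equation}\label{2.7}
\dot x\ge\tfrac12\Theta(\xi)+\delta^3\kappa\,\chi\Big(\frac r{2\delta^2}\Big)
\end{equation}
everywhere. In particular, the segment spends a time at most $C$ outside $U=\{\xi\le\rho^2/2\}$. Note that $\kappa=1$ on $U$. We write $\int_U$ for the integral over the times spent in $U$.

On $\{\xi\le\xi_0\}$, regard $f_\delta$ as a function $G(x,y,r,v)$. Hamilton's equations give $\dot u=2rG_v+8vG_r$, where
\[
G_v=\lambda(1-\kappa+\kappa\sigma)\ge\lambda\sigma,\qquad
G_r=\lambda\kappa\,\sigma_r\,v+y\Big[b'(r)+\frac{\delta\kappa}2\chi'\Big(\frac r{2\delta^2}\Big)\Big].
\]
Here $\sigma_r\ge0$, the bracket vanishes unless $\sigma=1$, and $8|v|\le4r$. By (\ref{2.5}),
\[
\dot u\ge\lambda\sigma r\qquad\text{on }\{\xi\le\xi_0\}.
\]
Let $\zeta=\chi(\xi/\xi_0)$. Where $\dot\zeta\ne0$ we have $f_\delta=f$ and $\dot x\ge\xi_0/4$, so $\int|\dot\zeta|\,dt\le A$. For any smooth increasing function $\Phi$, integration by parts now gives
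\begin{equation}\label{2.8}
\lambda\int_U\Phi'(u)\,\sigma r\,dt\le\int\zeta\,\frac d{dt}\Phi(u)\,dt\le A\sup_{\{\xi\le\xi_0\}}|\Phi(u)| .
\end{equation}
Taking $\Phi(u)=u$, we see that the time spent in $U\cap\{r\ge\delta^2\}$ is at most $A\delta^{-2}$. On $U\cap\{r\le\delta^2\}$ we have $\dot x\ge\delta^3$ by (\ref{2.7}). This proves the bound on the duration.

On $U$,
\[
f_\delta=y(x^2+y^2)+\lambda\sigma v+y\Big[b(r)+\delta^3\chi\Big(\frac r{2\delta^2}\Big)\Big].
\]
The Hessian of the second term has norm at most $A\sigma$, because $t\Theta'(t)+t^2|\Theta''(t)|\le A\Theta(t)$. The Hessian of the third term has norm at most $A$, and it vanishes unless $\sigma=1$. The dimension does not enter, since the Hessians of $r$ and $v$ have norms $2$ and $1$. Hence
\begin{equation}\label{2.9}
\|f_\delta''\|\le A\big(\sqrt{x^2+y^2}+\sigma\big)\qquad\text{on }U.
\end{equation}
The same computation gives $\|f_\delta''\|\le C$ everywhere. So the times outside $U$ contribute at most $C$ to (\ref{2.6}).

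By (\ref{2.7}) we have $\dot x\ge\frac12(x^2+y^2)$ on $U$. Therefore
\[
\sqrt{x^2+y^2}\le\delta^3+\frac{2\dot x}{\max(|x|,\delta^3)}\qquad\text{on }U.
\]
Next take $\Phi(u)=\operatorname{arsinh}(u/\delta^5)$. If $r\le\delta^5$, then $\sigma\le\delta^3$. Otherwise $\Phi'(u)\ge1/(2r)$, since $|u|\le r$. In both cases
\[
\sigma\le\delta^3+2\Phi'(u)\,\sigma r .
\]
We integrate these two inequalities, using (\ref{2.8}) and the bound on the duration. Each integral is at most $A\log(1/\delta)+C$, and (\ref{2.6}) follows from (\ref{2.9}).
\end{proof}

By Lemma \ref{time}, the scattering map $S_\delta$ of $f_\delta$ is a diffeomorphism for $\delta\le\delta_*$.

\begin{lem}\label{scat}
i) The derivatives of $S_\delta(z)$ and $S_\delta^{-1}(z)$ with respect to $(\delta,z)$, of orders $1,\dots,m+1$, are bounded by $C\delta^{-A}$.

\noindent ii) If $\delta'\le\delta$, then $S_{\delta'}=S_\delta$ outside $V(\delta)$.

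\noindent iii) If $S(z)$ is defined, then $S_\delta(z)=S(z)$ for all small $\delta$.
\end{lem}

\begin{proof}
Let $X_\delta$ and $\phi^t_\delta$ be the vector field and the flow of $f_\delta$. Choose $T=C\delta^{-3}$ larger than all crossing times for parameters near $\delta$. Then $S_\delta(z)$ is obtained from $\phi_\delta^T(-2,z)$ by dropping the $x$-coordinate.

A derivative $Y$ of order $i\ge1$ of $\phi^t_\delta(-2,z)$ with respect to $(\delta,z)$ has a bounded initial value and satisfies $\dot Y=DX_\delta\,Y+\Omega_i$. Here $\Omega_i$ is a polynomial, of degree at most $i+1$, in the derivatives of the flow of order less than $i$ and the derivatives of $X_\delta$ of order at most $i$. The latter are $O(\delta^{-i})$. By (\ref{2.6}) and Gronwall's inequality, the propagator of the homogeneous equation between any two times has norm at most $C\delta^{-A}$. Variation of constants and induction on $i$ give $|Y|\le C\delta^{-A_i}$ on $[0,T]$, where $A_i$ depends only on $i$. The same argument applies to the backward flow. This proves i).

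Statement ii) follows from Lemma \ref{thin} i).

For iii), note that $\{w=0\}$ is invariant for $f$ and for $f_\delta$. If $z=(E,0)$, then $S(z)=z=S_\delta(z)$. Otherwise $w$ does not vanish on the compact orbit segment that defines $S(z)$, so this segment misses $N_\delta$ for small $\delta$.
\end{proof}

\section{Removal of the periodic orbits}

We now place the plug in a linear flow and correct the return map. Let $2\le d\le k$, and fix $\alpha\in\R^d$ such that
\begin{equation}\label{3.1}
\dist(i\alpha,\Z^d)\ge c\,i^{-2/d}\qquad\text{for all }i\ge1 .
\end{equation}
Since $\sum i^{-2}<\infty$, almost every $\alpha$ satisfies this for some $c>0$. Let $\Lambda>4B+10$ be a large parameter. In this section $C$ and $c$ may depend on $\alpha$, but not on $\Lambda$ or on the index $j$ below.

Let $\mathcal Y$ be the space of points $z=(E,q,p)$ in which the first $d$ components of $q$ are taken modulo $\Lambda$. Let $R$ be the isometry of $\mathcal Y$ that adds $\Lambda\alpha$ to these components. Let $K_0\subset\mathcal Y$ be the compact $R$-invariant set on which $E$, $p$ and the vector of the last $k-d$ components of $q$ each have norm at most $B$. The ball $V_*$ embeds in $K_0$, so we may regard $S$ and $S_\delta$ as maps of $\mathcal Y$.

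Denote by $\mathcal G$ the group of smooth diffeomorphisms of $\mathcal Y$ that preserve $E$, are symplectic on each slice, and equal the identity outside $K_0$. For $h\in\mathcal G$ put
\[
[h]=\max\Big\{1,\ \max_{1\le i\le m+1}\ \sup\|D^ih\|^{1/i}\Big\}.
\]
The chain rule gives
\begin{equation}\label{3.2}
[h\circ g]\le C[h][g] .
\end{equation}
Moreover, if $\|\eta-\id\|_{C^m}\le1$, then
\begin{equation}\label{3.3}
\|h\eta h^{-1}-\id\|_{C^m}\le C\big([h][h^{-1}]\big)^{m+1}\|\eta-\id\|_{C^m}.
\end{equation}
To see this, write $h\eta h^{-1}-\id=(h\circ\eta-h)\circ h^{-1}$ and
\[
h(\eta(z))-h(z)=\int_0^1Dh\big(z+t(\eta(z)-z)\big)\,(\eta(z)-z)\,dt .
\]

The next lemma cancels a perturbation whose support returns late.

\begin{lem}\label{tower}
Let $V\subset K_0$ be compact, and suppose that $V,RV,\dots,R^LV$ are disjoint, where $L\ge1$. Let $\Psi^s\in\mathcal G$, $s\in[0,1]$, be a smooth isotopy with $\Psi^0=\id$ and $\Psi^s=\id$ outside $V$. Suppose that the derivatives of $(\Psi^s)^{\pm1}(z)$ in $(s,z)$, of orders $1,\dots,m+1$, are bounded by $D\ge1$. Then there are $g,\eta\in\mathcal G$ such that
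\[
\eta R\Psi^1=gRg^{-1},\qquad g|_V=\id,\qquad [g^{\pm1}]\le D,\qquad \|\eta-\id\|_{C^m}\le CD^{m+1}/L .
\]
\end{lem}

\begin{proof}
Put $\psi_i=\Psi^{1-(i-1)/L}$, so that $\psi_1=\Psi^1$ and $\psi_{L+1}=\id$. Each $\psi_i$ preserves $V$. For $1\le i\le L$ define
\[
g=R^i\psi_iR^{-i}\ \text{ on }R^iV,\qquad
\eta=R^{i+1}\psi_{i+1}\psi_i^{-1}R^{-i-1}\ \text{ on }R^{i+1}V,
\]
and let both maps be the identity elsewhere. Then $gRg^{-1}$ and $\eta R\Psi^1$ both equal $R\Psi^1$ on $V$. Both equal $R^{i+1}\psi_{i+1}\psi_i^{-1}R^{-i}$ on $R^iV$ for $1\le i\le L$, and both equal $R$ elsewhere.

The bound for $g^{\pm1}$ is immediate. The bound for $\eta$ follows from $\psi_{i+1}\psi_i^{-1}-\id=(\psi_{i+1}-\psi_i)\circ\psi_i^{-1}$ and $\|\psi_{i+1}-\psi_i\|_{C^m}\le CD/L$.
\end{proof}

\begin{lem}\label{aper}
There is $d_0(m)$ such that the following holds when $d\ge d_0(m)$ and $\Lambda$ is large. There is a $C^m$ map $\Gamma$ of $\mathcal Y$ which preserves $E$, is symplectic on each slice and equals the identity outside $K_0$, such that
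\[
\|\Gamma-\id\|_{C^m}\le C\Lambda^{-d/2}
\]
and the partially defined map $\Gamma RS$ has no periodic point.
\end{lem}

\begin{proof}
\emph{Step 1: the scales.} Put $\delta_0=1$, $S_0=\id$ and $V_0=V_*$. For $j\ge1$ put $\delta_j=\delta_*^{2^{j-1}}$, $S_j=S_{\delta_j}$ and $V_j=V(\delta_j)$. Then $V_{j+1}\subset V_j$.

We define isotopies $\Psi^s_j$ from $\id$ to $S_j^{-1}S_{j+1}$. Let $\Psi_0^s$ be the scattering map of $(1-s)y+sf_{\delta_1}$. It is defined everywhere, because $\dot x\ge1-s$ for $s<1$ and Lemma \ref{time} applies for $s=1$. For $j\ge1$ let
\[
\Psi^s_j=S_j^{-1}\,S_{(1-s)\delta_j+s\delta_j^2}.
\]
By Lemma \ref{scat}, $\Psi_j^s=\id$ outside $V_j$, and the derivative bound in Lemma \ref{tower} holds with $D=C\delta_j^{-A}$. We fix this value of $A$ for the rest of the proof.

Suppose that $z$ and $R^iz$ both lie in $V_j$, with $i\ge1$. These points have the same $E$ and $p$. Lemma \ref{thin} ii) gives $\Lambda\dist(i\alpha,\Z^d)\le C\delta_j^{1/3}$, and for $j=0$ this is trivial. By (\ref{3.1}), for large $\Lambda$ there are positive integers
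\begin{equation}\label{3.4}
L_j\ge c\,\Lambda^{d/2}\delta_j^{-d/6}
\end{equation}
such that $V_j,RV_j,\dots,R^{L_j}V_j$ are disjoint. Let $g_j,\eta_j$ be the maps given by Lemma \ref{tower}.

\emph{Step 2: the conjugacies.} Define $h_0=\Gamma_0=\id$ and
\[
h_{j+1}=h_jg_j,\qquad \Gamma_{j+1}=h_j\eta_jh_j^{-1}\Gamma_j .
\]
Since the sets $V_j$ decrease, $h_j=\id$ on $V_j$. Since $\Psi_j^1=\id$ outside $V_j$, the maps $h_j$ and $\Psi_j^1$ commute. We claim that
\begin{equation}\label{3.5}
\Gamma_jRS_j=h_jRh_j^{-1}.
\end{equation}
This holds for $j=0$. If it holds for $j$, then
\[
\Gamma_{j+1}RS_{j+1}=h_j\eta_jh_j^{-1}\,h_jRh_j^{-1}\,\Psi_j^1=h_j\,\eta_jR\Psi_j^1\,h_j^{-1}=h_{j+1}Rh_{j+1}^{-1}.
\]

\emph{Step 3: convergence.} We have $\prod_{i<j}\delta_i\ge\delta_j$, and $\delta_j$ decays faster than any geometric sequence. So (\ref{3.2}) gives
\begin{equation}\label{3.6}
[h_j^{\pm1}]\le\prod_{i<j}C\delta_i^{-A}\le C\delta_j^{-A-1}.
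\end{equation}
Choose an integer
\[
d_0(m)\ge6\big((3A+2)(m+1)+A+2\big).
\]
This number depends only on $m$, because $A$ is independent of $k$ and $d$. Let $d\ge d_0(m)$. By Lemma \ref{tower} and (\ref{3.4}),
\[
\|\eta_j-\id\|_{C^m}\le C\Lambda^{-d/2}\delta_j^{\,d/6-A(m+1)},
\]
which is at most $1$ for all $j$ if $\Lambda$ is large. Then (\ref{3.3}) and (\ref{3.6}) yield
\[
\|h_j\eta_jh_j^{-1}-\id\|_{C^m}\le C\Lambda^{-d/2}\delta_j^{A+2}.
\]
Now $\Gamma_{j+1}-\Gamma_j=(h_j\eta_jh_j^{-1}-\id)\circ\Gamma_j$. This difference satisfies a bound of the same form as long as $\|\Gamma_j-\id\|_{C^m}\le1$. For large $\Lambda$, induction shows that this condition holds for all $j$. Hence $\Gamma_j$ converges in $C^m$ to a map $\Gamma$, and
\begin{equation}\label{3.7}
\|\Gamma-\Gamma_j\|_{C^m}\le C\Lambda^{-d/2}\delta_j^{A+2}\qquad(j\ge0).
\end{equation}

\emph{Step 4: no periodic points.} Suppose that $z_{i+1}=\Gamma RS(z_i)$ for $0\le i<N$ and that $z_N=z_0$. By Lemma \ref{scat} iii), for large $j$ we have $S(z_i)=S_j(z_i)$ for every $i$. Put $z_i'=h_j^{-1}(z_i)$. By (\ref{3.5}), (\ref{3.6}) and (\ref{3.7}),
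\[
\dist(z'_{i+1},Rz'_i)\le[h_j^{-1}]\,\|\Gamma-\Gamma_j\|_{C^0}\le C\delta_j .
\]
Since $R$ is an isometry,
\[
\Lambda\dist(N\alpha,\Z^d)=\dist(z_0',R^Nz_0')\le CN\delta_j .
\]
Letting $j\to\infty$ contradicts (\ref{3.1}).
\end{proof}

It remains to realize $\Gamma$ by a Hamiltonian.

\begin{lem}\label{susp}
For large $\Lambda$ there is a $C^m$ function $\tilde f(x,y,w)$ on $[-4,-3]\times\mathcal Y$ with $\tilde f_y>0$, equal to $y$ near $x=-4$, near $x=-3$ and for $(y,w)\notin K_0$, whose flow induces the map $\Gamma$ from $\{x=-4\}$ to $\{x=-3\}$.
\end{lem}

\begin{proof}
Write $\Gamma(E,q,p)=(E,Q,P)$. Since $\Gamma$ is $C^1$-close to the identity, $(E,q,P)$ are global coordinates. On each slice the $1$-form
\[
(Q-q)\cdot dP+(p-P)\cdot dq
\]
is closed and vanishes outside $K_0$. Integrating in $P_1$ from $-\infty$ gives a primitive $W(E,q,P)$. It vanishes outside $K_0$, because the complement of $K_0$ in each slice is connected. The functions $W$, $W_q$ and $W_P$ are small in $C^m$.

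The equations $Q=q+sW_P$, $p=P+sW_q$ therefore define an isotopy from $\id$ to $\Gamma$. By the Hamilton--Jacobi equation, it is generated on each slice by the $C^m$-small Hamiltonian $G_s(E,Q,P)=W(E,q,P)$, where $q$ is determined by $Q=q+sW_P$.

Let $\vartheta:[-4,-3]\to[0,1]$ be smooth, equal to $0$ near $-4$ and to $1$ near $-3$. The equation
\[
y=E-\vartheta'(x)\,G_{\vartheta(x)}(E,w)
\]
has a unique solution $E=\tilde f(x,y,w)$. It is of class $C^m$, and $\tilde f_y>0$. Differentiation gives $\tilde f_w/\tilde f_y=\vartheta'\,\partial_wG_{\vartheta}$. So on each level of $\tilde f$, with $x$ as the time variable, $w$ follows the isotopy.
\end{proof}

\noindent\emph{Proof of Theorem \ref{thm3}.}
Free orbits of the torus are dense, so $O$ contains one. We use the standard local normal form near a free orbit \cite{GS}. It provides symplectic coordinates
\[
(\theta,I,q'',p'')\in(\R/2\pi\Z)^{d+1}\times\R^{d+1}\times\R^{2(k-d)},
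\]
defined for small $(I,q'',p'')$, in which the torus translates $\theta$ and $\mathcal I=I+\mathrm{const}$.

Almost every $a$ has the form $a_0(1,\alpha)$, with $a_0\ne0$ and $\alpha$ satisfying (\ref{3.1}). Write $\theta=(\theta_0,\theta')$ and $I=(I_0,I')$, and set
\[
(x,\ y,\ q,\ p)=\frac\Lambda{2\pi}\big(\theta_0,\ \ I_0+\alpha\cdot I',\ \ (\theta'-\theta_0\alpha,\,q''),\ \ (I',p'')\big).
\]
This change of variables multiplies the symplectic form by a constant, which only rescales time. The function $\langle a,\mathcal I\rangle$ becomes $c_1y+c_2$ with $c_1\ne0$. The new variables lie in $\R\times\mathcal Y$, with $(x+\Lambda,z)$ identified with $(x,Rz)$, where $z=(y,w)$. For large $\Lambda$, the compact invariant set $K=\{z\in K_0\}$ lies in the coordinate neighbourhood and in $O$.

On the fundamental domain $-4\le x\le\Lambda-4$, define
\[
\hat f=\tilde f\ \text{ for }-4\le x\le-3,\qquad \hat f=f\ \text{ for }|x|\le2,\qquad \hat f=y\ \text{ elsewhere}.
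\]
The function $F=c_1\hat f+c_2$ extends by $\langle a,\mathcal I\rangle$ to a $C^m$ function on $M$. This gives i).

Along the flow of $\hat f$ we have $\dot x\ge0$. Consider a rest point or a periodic orbit in $K$. If $x$ is constant on it, then it lies in the plug, and so it is the origin, by the remark following (\ref{2.3}). Otherwise it winds around in the $x$-direction and gives a periodic point of the return map to $\{x=-2\}$. This return map is $\Gamma RS$, which has no periodic point by Lemma \ref{aper}. This proves ii), and iii) follows from (\ref{2.3}). \hfill$\Box$

\section{Examples}

We obtain Theorems \ref{thm1} and \ref{thm2} by lifting the function of Theorem \ref{thm3} to a circle bundle. That function is not a small perturbation of $\langle a,\mathcal I\rangle$. However, it enters the lift with an arbitrarily small factor, and this gives convexity.

Let $H_0=\frac12|z|^2$ on $\C^n\setminus\{0\}$, or let $H_0$ be the round norm on $T^*S^n$ minus the zero section. In both cases $H_0$ generates a free circle action of period $2\pi$. The quotient $M=H_0^{-1}(1)/S^1$ is a closed symplectic manifold of dimension $2n-2$, so $k=n-2$. Let $\pi$ be the projection to $M$ that is constant on rays. For $F\in C^m(M)$ put
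\begin{equation}\label{4.1}
H=H_0\,(1+\epsilon\,F\circ\pi).
\end{equation}
As $\epsilon\to0$, $H$ tends to $H_0$ in $C^m$ on compact sets. So for small $\epsilon>0$ it defines a strictly convex $C^m$ hypersurface in the first case, and the dual norm of a $C^m$ Finsler metric in the second.

The flow of $H$ commutes with dilations and with the circle action. By symplectic reduction, $\pi$ maps it to the Hamiltonian flow of $\epsilon F$. Hence every closed orbit in $H^{-1}(1)$ projects to a rest point or to a periodic orbit of $F$. Over each rest point there is exactly one closed orbit, namely the fibre. If $\tau$ is its period, its linearized Poincar\'e map is conjugate to the linearized flow of $F$ at time $\epsilon\tau$.

Suppose that $M$ carries a torus action as in Theorem \ref{thm3}. Apply the theorem, with the same $a$, in $l$ disjoint invariant open sets consisting of free orbits. Let $F$ be the resulting function, and let $K$ be the union of the $l$ compact sets. Outside $\pi^{-1}(K)$ the flow of $H$ is the same as for $F=\langle a,\mathcal I\rangle$. Inside $\pi^{-1}(K)$, the level $H^{-1}(1)$ has exactly $l$ closed orbits. Their linearized Poincar\'e maps have the eigenvalues
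\begin{equation}\label{4.2}
1,\ 1\qquad\text{and}\qquad e^{\pm\epsilon\tau\nu}\quad(n-2\text{ times each}).
\end{equation}

\noindent\emph{Proof of Theorem \ref{thm1}.}
Here $M=\C P^{n-1}$ with its standard action of $\T^{n-1}$, and we take $n_0(m)=d_0(m)+2$. For $F=\langle a,\mathcal I\rangle$, formula (\ref{4.1}) becomes
\[
H=\frac12\sum_{j=1}^n(1+\epsilon a_j)|z_j|^2,\qquad a_n=0 .
\]
We may assume that $a_1,\dots,a_n$ are distinct. For all but countably many $\epsilon$, the ratios $(1+\epsilon a_i)/(1+\epsilon a_j)$ with $i\ne j$ are irrational. The closed orbits of this ellipsoid are then the $n$ coordinate circles, which are nondegenerate and elliptic. They lie over fixed points of the torus, and hence outside $\pi^{-1}(K)$.

The modified hypersurface therefore has exactly $n+l$ closed characteristics. The Floquet multipliers of the $l$ new ones are those in (\ref{4.2}), together with the two trivial multipliers $1$. \hfill$\Box$

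\medskip
\noindent\emph{Proof of Theorem \ref{thm2}.}
Here $M$ is the space of oriented great circles. The maximal torus of $SO(n+1)$ has dimension $N=[\frac{n+1}2]$. It acts on $M$ with finite kernel, and we divide by this kernel. Theorem \ref{thm3} applies when $N\ge d_0(m)+1$.

For $F=\langle a,\mathcal I\rangle$, formula (\ref{4.1}) gives Katok's metric \cite{Ka1,Zi}. Its flow at time $t$ is the round geodesic flow composed with the rotation by the angles $\epsilon a_jt$ in the $N$ coordinate planes. We choose $a$, and then an arbitrarily small $\epsilon$, so that $1,\epsilon a_1,\dots,\epsilon a_N$ are rationally independent.

An orbit closes at time $t>0$ only if this rotation maps the plane of the corresponding great circle to itself, turning it by the angle $-t$. Suppose that the plane is not a coordinate plane. Then $e^{it}$ is an eigenvalue of two different blocks of the rotation, where a fixed axis counts as a block with $a_j=0$. So $t(1\pm\epsilon a_j)$ and $t(1\pm\epsilon a_{j'})$ lie in $2\pi\Z$ for some $j\ne j'$ and some choice of signs. This contradicts rational independence.

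Hence Katok's metric has exactly $2N$ prime closed geodesics, and they lie over fixed points of the torus. The modified metric has these $2N$ and exactly $l$ others, whose linearized Poincar\'e maps have the eigenvalues (\ref{4.2}). \hfill$\Box$

\begin{thebibliography}{99}

\bibitem{AK} D. V. Anosov and A. B. Katok, New examples in smooth ergodic theory. Ergodic diffeomorphisms, Trans. Moscow Math. Soc. 23 (1970), 1--35.

\bibitem{CGG1} E. \c{C}ineli, V. L. Ginzburg and B. Z. G\"urel, Closed orbits of dynamically convex Reeb flows: towards the HZ- and multiplicity conjectures, arXiv:2410.13093.

\bibitem{CGG2} E. \c{C}ineli, V. L. Ginzburg and B. Z. G\"urel, On the Hofer--Zehnder conjecture for Reeb flows without symmetry, arXiv:2611.17542.

\bibitem{CGGM} E. \c{C}ineli, V. L. Ginzburg, B. Z. G\"urel and M. Mazzucchelli, Invariant sets and hyperbolic closed Reeb orbits, arXiv:2309.04576.

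\bibitem{Ek} I. Ekeland, Convexity Methods in Hamiltonian Mechanics, Springer, Berlin, 1990.

\bibitem{GRZ} H. Geiges, N. R\"ottgen and K. Zehmisch, Trapped Reeb orbits do not imply periodic ones, Invent. Math. 198 (2014), 211--217.

\bibitem{Gi} V. L. Ginzburg, An embedding $S^{2n-1}\to\R^{2n}$, $2n-1\ge7$, whose Hamiltonian flow has no periodic trajectories, Internat. Math. Res. Notices (1995), no. 2, 83--97.

\bibitem{GS} V. Guillemin and S. Sternberg, Symplectic Techniques in Physics, Cambridge University Press, 1984.

\bibitem{HWZ} H. Hofer, K. Wysocki and E. Zehnder, The dynamics on three-dimensional strictly convex energy surfaces, Ann. of Math. 148 (1998), 197--289.

\bibitem{HO} X. Hu and Y. Ou, Stability of closed characteristics on compact convex hypersurfaces in $\R^{2n}$, arXiv:1405.4057.

\bibitem{HOW} X. Hu, Y. Ou and P. Wang, Trace formula for linear Hamiltonian systems with its applications to elliptic Lagrangian solutions, Arch. Ration. Mech. Anal. 216 (2015), 313--357.

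\bibitem{HW} X. Hu and P. Wang, Eigenvalue problem of Sturm--Liouville systems with separated boundary conditions, Math. Z. 283 (2016), 339--348.

\bibitem{Ka1} A. B. Katok, Ergodic perturbations of degenerate integrable Hamiltonian systems, Math. USSR Izv. 7 (1973), 535--571.

\bibitem{Ka2} A. Katok, Bernoulli diffeomorphisms on surfaces, Ann. of Math. 110 (1979), 529--547.

\bibitem{LO} L. Liu and Y. Ou, Three elliptic closed characteristics on the non-degenerate compact convex hypersurfaces in $\R^6$, arXiv:2603.12656.

\bibitem{Lo} Y. Long, Precise iteration formulae of the Maslov-type index theory and ellipticity of closed characteristics, Adv. Math. 154 (2000), 76--131.

\bibitem{LZ} Y. Long and C. Zhu, Closed characteristics on compact convex hypersurfaces in $\R^{2n}$, Ann. of Math. 155 (2002), 317--368.

\bibitem{Pu} C. C. Pugh, The closing lemma, Amer. J. Math. 89 (1967), 956--1009.

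\bibitem{WHL} W. Wang, X. Hu and Y. Long, Resonance identity, stability, and multiplicity of closed characteristics on compact convex hypersurfaces, Duke Math. J. 139 (2007), 411--462.

\bibitem{Wi} F. W. Wilson, On the minimal sets of non-singular vector fields, Ann. of Math. 84 (1966), 529--536.

\bibitem{Zi} W. Ziller, Geometry of the Katok examples, Ergodic Theory Dynam. Systems 3 (1983), 135--157.

\end{thebibliography}

\end{document}
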